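# The gap of greedy allocation on the square torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Balls arrive at the edges of the $L\times L$ torus and each is placed at the less loaded endpoint. We prove that the expected difference between the largest and smallest loads is $O(\log L)$ at all times, and has exact order $\log L$ in equilibrium. This improves the bound $O(L\log L)$ of Peres, Talwar and Wieder and answers a question of Okechukwu. The proof combines Lyapunov functions with a Nash inequality for the effect of one extra ball. The main difficulty is that an extra ball cannot cross an edge whose endpoints have very different loads.

## 1 Introduction

This paper concerns the long run imbalance of the graphical two-choice process. There is a bin at each vertex of a graph. Balls arrive at uniformly random edges and each must be placed at an endpoint of its edge. The *greedy* rule takes the endpoint with the smaller load, and its performance is measured by the *gap* between the largest and smallest loads. On the complete graph this is the process of Azar et al. [2], and other graphs were first treated by Kenthapadi and Panigrahy [6]. Peres, Talwar and Wieder [14] bounded the gap in terms of edge expansion, uniformly in the number of balls. On the $L\times L$ torus their bound is $O(L\log L)$, and we know of no better published bound for the greedy rule there.

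The analogy with the planar Gaussian free field predicts a gap of order $\log L$, and no rule can do better, see [4] and [11]. Small upper bounds have been obtained by changing the process. Bansal and Feldheim [4] reach a polylogarithmic gap with a rule that reads distant loads, and optimal rules are studied further in [12]. Okechukwu [11] obtains $O((\log L)^{3/2})$ over polynomial time horizons for a smoothed rule. Kraizberg, as reported in [11], obtains $O(\log L)$ when the two loads are averaged after each arrival. It is asked in [11, Section 9] whether the greedy rule, or any monotone rule that reads only the two endpoints, has expected gap $O(\log L)$.

Our main result, Theorem 5, shows that the greedy rule does. Theorems 1 and 2 first bound the fluctuations of a load by an arbitrarily small power of time. We use them in Theorem 3 to show that the effect of an extra ball spreads at the diffusive rate, with a constant that does not depend on $L$. An induction on scales then gives the exponential tail bound of Theorem 4, and a drift argument extends the resulting bound on the gap to all times.

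Several tools come from earlier work. The coupling with one extra ball, its description by averaging operators, its diffusive range and its relation to variances are in Okechukwu [11], where they give lower bounds. We prove the versions we need. Lemma 2 compares the drift of a Lyapunov function with its drift under a static rule, as in MacPhee, Menshikov and Vachkovskaia [8]. Its quadratic and exponential cases correspond to estimates in [13] and [14]. We also use the semigroup interpolation of Bakry and Émery (see [3]), Nash's method [10] with waiting time weights in the spirit of Mourrat and Otto [9], and the coupling by change of measure of Arnaudon, Thalmaier and Wang [1].

### 1.1 Model details and notation

Let $\mathbb T_L=(\mathbb Z/L\mathbb Z)^2$ with $L\ge3$. A *state* is a vector $h\in\mathbb Z^{\mathbb T_L}$ of loads. Its *oscillation* on a set is its maximum minus its minimum there, and $\operatorname{Gap}h$ is its oscillation on $\mathbb T_L$. An *arrow* is an ordered pair of neighbouring sites, so each site meets eight arrows.

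**Definition 1.** The *target* $z(a,h)$ of the arrow $a=(x,y)$ is $x$ if $h_x\le h_y$, and $y$ otherwise. In the *greedy process* $X(t)$ the arrows ring as independent Poisson processes of rate $1/2$, and each ring adds one ball at the current target of the arrow.

Thus each edge receives balls at rate 1 and ties are broken fairly. Site $z$ grows at rate $\lambda_z(h)=\frac12\#\{a:z(a,h)=z\}\le4$. We write $\mathbf P_h$ for the law from $h$, $P_t$ for the semigroup and $\mathcal F_t$ for the filtration of the rings. The process started from $0$ is called *flat*. Put
$$\xi_x(t)=X_x(t)-2t,\qquad v(t)=v_L(t)=1+\sup_{s\le t}\mathbf E_0\,\xi_x(s)^2 .$$
By symmetry $\mathbf E_0\xi_x(t)=0$.

For a function $f$ of the state, let $\nabla f(h)$ be the vector with entries
$$\nabla_af(h)=f(h+e_{z(a,h)})-f(h).$$
The generator is $\mathcal Lf=\frac12\sum_a\nabla_af$. Norms are taken with counting measure, and $\|\cdot\|$ is the $\ell^2$ norm.

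**Definition 2.** A site $x$ is *$k$-tame* if $|h_x-h_y|\le k$ for all its neighbours $y$. It is a *pit* if $h_x<h_y$ for all its neighbours $y$.

*Remark 1.* All eight arrows meeting a pit have it as their target. A $k$-tame site $x$ is a pit one unit of time later with probability at least $c_k>0$. It suffices that each arrow $(y,x)$ rings just until $h_y>h_x$, and that no other arrow meeting $x$ or its neighbours rings.

A *square of side $\ell$* is a translate of $\{1,\dots,\ell\}^2$. It is *at $x$* if its centre, rounded down, is $x$. The edge isoperimetric inequality for grids [5], applied to level sets, gives for every function $g$ on a square $B$
$$\min_c\|g-c\|\le C\sum_{x\sim y\in B}|g_x-g_y|.\tag{1.1}$$
Constants $c,C>0$ may change from line to line and never depend on $L$. We have made no attempt to keep the numerical exponents small.

### 1.2 Results

We start with two rough bounds for the flat process.

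**Theorem 1.** *For every $\varepsilon>0$ there is $C$ such that $v_L(t)\le Ct^\varepsilon$ whenever $1\le t\le L^2$.*

**Theorem 2.** *For every $\varepsilon>0$ there is $\delta>0$ such that, for all large $t$,*
$$\mathbf P_0\big(|\xi_x(s)|>t^\varepsilon\big)\le\exp(-t^\delta)\qquad\text{whenever } s\le t\le L^2 .$$

The next result gives the diffusive rate of decay. A bound $H$ on the gap determines when the decay begins, but does not affect the constants.

**Theorem 3.** *There are absolute constants $H_0,C,c$ with the following property. Let $H\ge H_0$ be an integer, let $\min(T,L)\ge H^{10^5}$, and suppose $\|\nabla f\|_1\le1$ at every state. Let $u=\nabla P_Tf(h)$ and let $\bar u$ be the constant vector with the same mean. Then*
$$\|u-\bar u\|^2\le\frac CT\,e^{-cT/L^2}+CL^4\,\mathbf P_h\Big(\sup_{s\le T}\operatorname{Gap}X(s)>H\Big).$$

The integral of $1/T$ produces the logarithm in the last two results.

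**Theorem 4.** *There are $A,\theta>0$ such that $\mathbf P_0(|\xi_x(t)|\ge k)\le L^Ae^{-\theta k}$ for all $k\ge0$ and $t\le L^2\log L$.*

**Theorem 5.** *Modulo constant vectors, the greedy process on $\mathbb T_L$ has a unique invariant law $\pi$, and*
$$c\log L\le\mathbf E_\pi\operatorname{Gap}\le C\log L .$$
*For the flat process the expected gap is at most $C\log L$ at every time, and also after every fixed number of balls.*

*Remark 2.* The logarithmic lower bound is known [4, 11], and we include its short proof for completeness. The upper bounds are new. We do not identify the leading constant.

## 2 Proofs

### 2.1 Preliminaries for Theorem 1

**Lemma 1.** *Let $X,X'$ be greedy processes driven by the same rings, and let $w=X-X'$.*

*(i) No ring increases $\sum_x\varphi(w_x)$, for any convex $\varphi$. In particular $\max w$ never increases and $\min w$ never decreases.*

*(ii) For every integer $k\ge0$ and real $c$,*
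$$\int_0^\infty\sum_x\mathbf P\big(x\text{ is $k$-tame in }X'(s)\text{ but not $(k+1)$-tame in }X(s)\big)\,ds\le C_k\,\mathbf E\|w(0)-c\|^2 .$$

*Proof.* (i) A ring changes $w$ only if its two targets differ, say $x$ in $X'$ and $y$ in $X$. Then $X'_x\le X'_y$ and $X_x\ge X_y$, not both with equality. So $w_x\ge w_y+1$, and the ring moves one unit of $w$ from $x$ to $y$. This proves (i), and shows that $\|w-c\|^2$ falls by $2(w_x-w_y-1)$.

(ii) On the stated event some edge $\{y,z\}$ containing $x$ has $X_y-X_z\ge k+2$ and $|X'_y-X'_z|\le k$. With probability at least $c_k$, in the next unit of time the arrow $(y,z)$ rings $k+1$ times and no other arrow meeting $y$ or $z$ rings. The first of these rings that finds $X'_y\le X'_z$ also finds $X_y\ge X_z+2$, so it lowers $\|w-c\|^2$ by at least 2. There are at most $\|w(0)-c\|^2/2$ such rings in all. Summing over $x$ and integrating over $s$ gives (ii). ∎

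In particular, if $X^0$ is the flat process driven by the same rings as $X$, then for $p=2,\infty$
$$\|X(t)-X^0(t)-c\|_p\le\|X(0)-c\|_p,\qquad|\operatorname{Gap}X(t)-\operatorname{Gap}X^0(t)|\le\operatorname{Gap}X(0).\tag{2.1}$$

**Lemma 2.** *Let $\varphi\in C^2$ be convex, with $\varphi''$ of at most exponential growth, and put $\varphi^*(y)=\sup_{[y,y+1]}\varphi''$. For neighbours $x,y$,*
$$\frac d{dt}\mathbf E_0\varphi(\xi_x)\le2\,\mathbf E_0\varphi^*(\xi_x)-\mathbf E_0|\varphi'(\xi_x)-\varphi'(\xi_y)| .$$

*Proof.* The centring $2t$ is the load given by the static rule that splits every edge evenly. So, with $m=\min(\xi_x,\xi_y)$, the edge $\{x,y\}$ contributes
$$\varphi(m+1)-\varphi(m)-\tfrac12\varphi'(\xi_x)-\tfrac12\varphi'(\xi_y)\le\tfrac12\varphi^*(m)-\tfrac12|\varphi'(\xi_x)-\varphi'(\xi_y)|$$
to the drift of $\sum_z\varphi(\xi_z)$. Sum over edges and use the symmetry of the torus. ∎

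Taking $\varphi(y)=y^2/2$ and $\varphi(y)=|y|^3/3$ gives
$$\int_0^t\mathbf E_0|X_x-X_y|\,ds\le2t,\qquad\int_0^t\mathbf E_0(X_x-X_y)^2ds\le16t\sqrt{v(t)},\qquad v(t)\le1+4t.\tag{2.2}$$
By Markov's inequality, at an independent time uniform on $[0,t]$ or on $[t/2,t]$, a given site of the flat process is 32-tame with probability at least $1/2$.

Next we describe how gradients evolve, following [11, Section 3]. Let $Q_z=Q_z^h$ be the orthogonal projection that averages a vector over the arrows with target $z$ in $h$ and leaves its other entries alone.

**Lemma 3.** *Let $f$ have bounded gradient. Then*
$$\nabla\mathcal Lf(h)=\sum_z\lambda_z(h)\big[Q_z^h\nabla f(h+e_z)-\nabla f(h)\big].\tag{2.3}$$
*Consequently $\nabla P_tf(h)=\mathbf E_h[Q^{(1)}\cdots Q^{(n)}\nabla f(X(t))]$, where the $Q^{(i)}$ are the projections belonging to the successive balls in $[0,t]$.*

*Proof.* Let $a$ have target $x$. The $a$-entry on the left of (2.3) is $\frac12\sum_b[\nabla_bf(h+e_x)-\nabla_bf(h)]$. Group the arrows $b$ by their target $z$ in $h$. The group $z=x$ gives the term $z=x$ on the right. The target of an arrow changes only when that target receives a ball, so a group $z\ne x$ gives
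$$\lambda_z\big[f(h+e_x+e_z)-f(h+e_x)-f(h+e_z)+f(h)\big]=\lambda_z\big[\nabla_af(h+e_z)-\nabla_af(h)\big].$$
This proves (2.3). The total rate is constant, so the second formula follows by exponentiating. ∎

The projections are doubly stochastic. Hence any bound on $\|\nabla f\|_p$ that holds at all states also holds for $\|\nabla P_tf\|_p$, and $\|\nabla P_tf\|^2\le P_t\|\nabla f\|^2$.

The martingale $Z_s=P_{T-s}f(X(s))-P_Tf(h)$ has predictable quadratic variation $\langle Z\rangle_T=\frac12\int_0^T\|\nabla P_{T-s}f(X(s))\|^2ds$. Therefore
$$\operatorname{Var}_hf(X(T))=\mathbf E_h\langle Z\rangle_T\le\tfrac T2\,\mathbf E_h\|\nabla f(X(T))\|^2.\tag{2.4}$$
Since $e^y-1-y\le y^2$ for $|y|\le1$, we also have
$$\mathbf E_h\exp\big(\theta Z_T-\theta^2\langle Z\rangle_T\big)\le1\qquad\text{if }|\theta|\sup\|\nabla f\|_\infty\le1.\tag{2.5}$$

**Responses.** Let $U_s=P_{T-s}f+\int_0^{T-s}P_{s'}\psi\,ds'$, where $f$ and $\psi$ have bounded gradients. We call $u(s)=\nabla U_s(X(s))$ a *response*. The *source* $\psi$ is zero except in Lemmas 7 and 9. Let $\Delta_zu$ be the jump of $u$ caused by a ball at $z$, and put
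$$\gamma_a=\sum_z\lambda_z(\Delta_zu_a)^2,\qquad\gamma_x=\sum_{a\ni x}\gamma_a,\qquad\Xi_x=\max_{a,b\ni x}|u_a-u_b|,$$
$$\mathcal E(s)=\mathbf E\|u(s)\|^2,\qquad D(s)=\mathbf E\sum_a\gamma_a(s).$$

Arrows with the same target carry the same value of $u$. So $Q_zu=u$, and $\Xi_x=0$ when $x$ is a pit. By (2.3), $u$ is a martingale plus the time integral of the drift
$$\sum_z\lambda_z(I-Q_z)\Delta_zu-\nabla\psi.\tag{2.6}$$
The sum in (2.6) is orthogonal to $u$, and its entry at an arrow with target $x$ is at most $2\sqrt{\gamma_x}$ in absolute value. Hence
$$\mathcal E'=D-2\,\mathbf E\langle u,\nabla\psi\rangle.\tag{2.7}$$
By Doob's inequality, for $a=(x,y)$ and $t\ge1$,
$$\mathbf E\sup_{s'\le t}\big(u_a(s+s')-u_a(s)\big)^2\le Ct\int_s^{s+t}\mathbf E\big(\gamma_x+\gamma_y+\|\nabla\psi\|_\infty^2\big).\tag{2.8}$$
When $\psi=0$ the drift has mean zero over the arrows. Everything in this paragraph then holds also for the *centred response* $u-\bar u$, with $\gamma$, $\mathcal E$ and $D$ computed from $u-\bar u$.

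The following lemma is a first, inefficient, Nash inequality.

**Lemma 4.** *Fix integers $1\le J<N$. Let $b\ge4$, $T=b^N$ and $\tau=b^J$. There are events $\mathcal B_x(s)$ such that, for every real $c$,*
$$\frac1T\int_{T/2}^T\sum_x\mathbf P_h(\mathcal B_x(s))\,ds\le\frac C\tau\big(\|h-c\|^2+L^2v(T)\big),\tag{2.9}$$
*and such that, for every $f$ with $\|\nabla f\|_1\le1$ and $\|\nabla f\|_\infty\le\mu$ at all states,*
$$\|\nabla P_Tf(h)\|^2\le C\Big[\frac{b^2v(\tau)}T+\frac1{L^2}+\frac{\sqrt\mu}T\int_{T/2}^T\sum_x\mathbf E_h\big(\Xi_x(s);\mathcal B_x(s)\big)ds\Big].\tag{2.10}$$
*The events do not depend on $f$, and $C$ depends only on $N$.*

*Proof.* **Comparison processes.** Fix $x$ and $s\in[T/2,T]$. For $1\le j\le J$ let $\sigma_j$ be uniform on $[b^j/2,b^j]$, independently of everything else. Start a flat process at time $s-1-\sigma_j$, using the same rings as $X$. Let $A_j$ be the event that $x$ is $(32+j)$-tame in this process at time $s-1$. Let $A_{J+1}$ be the event that $x$ is $(33+J)$-tame in $X(s-1)$. Put
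$$E_j=A_j\setminus A_{j+1},\qquad F_j=\bigcup_{j\le i<J}E_i,\qquad\mathcal G_j=\mathcal F_{s-1-b^j}.$$
The $\sigma$-fields $\mathcal G_j$ do not include the auxiliary times. The event $A_j$ is independent of $\mathcal G_j$ and has probability at least $1/2$. Each $F_j$ is independent of $\mathcal G_J$.

For $j<J$, use the variables $\sigma_j$ and $\sigma_{j+1}-\sigma_j\in[0,b^{j+1}]$, whose joint density is at most $4b^{-2j-1}$. Integrating in the first by Lemma 1(ii), and using translation invariance, gives $\mathbf P(E_j)\le Cv(\tau)/b^j$. Hence $\mathbf P(F_j)\le Cv(\tau)/b^j$.

Define
$$\mathcal B_x(s)=\{\mathbf P(E_J\mid\mathcal G_j)>1/8\text{ for some }j\le J\}.$$
Its probability is at most $8J\,\mathbf P(E_J)$. Use the variables $\sigma_J$ and $s'=s-1-\sigma_J$, and apply Lemma 1(ii) again. This gives
$$\int_{T/2}^T\sum_x\mathbf P(E_J)\,ds\le\frac C\tau\int_0^T\mathbf E_h\|\xi(s')-c\|^2ds',$$
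and (2.9) follows from (2.1).

**The oscillation at a site.** Let $G_j\in\mathcal G_j$ be the event that both $\mathbf P(F_j\mid\mathcal G_j)$ and $\mathbf P(E_J\mid\mathcal G_j)$ are at most $1/8$. On $G_j$ we have $\mathbf P(A_{J+1}\mid\mathcal G_j)\ge1/4$. By Remark 1, $\Xi_x(s)$ then vanishes with conditional probability at least $c$.

A random variable that vanishes with probability at least $c$ has second moment at most $1/c$ times its variance. Apply (2.4) to $\Xi_x(s)$, regarded as a function of $X(s)$. We obtain
$$\mathbf E(\Xi_x^2\mid\mathcal G_j)\le Cb^j\,\mathbf E(\gamma_x\mid\mathcal G_j)\quad\text{on }G_j,$$
where $\Xi_x$ and $\gamma_x$ are taken at time $s$.

Let $I$ be the least $j$ with $\mathbf P(F_j\mid\mathcal G_j)\le1/8$. It exists because $F_J=\emptyset$. Write $\tilde{\mathbf E},\tilde{\mathbf P}$ for conditioning on $\mathcal G_J$. Markov's inequality applied to $\mathbf P(F_{j-1}\mid\mathcal G_{j-1})$ gives $\tilde{\mathbf P}(I=j)\le Cv(\tau)/b^{j-1}$, and this is trivial for $j=1$. Outside $\mathcal B_x(s)$, the event $I=j$ implies $G_j$. So by Cauchy–Schwarz
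$$\tilde{\mathbf E}\big(\Xi_x;\mathcal B_x(s)^c\big)\le\sum_j\tilde{\mathbf P}(I=j)^{1/2}\big(Cb^j\tilde{\mathbf E}\gamma_x\big)^{1/2}\le C\big(b\,v(\tau)\,\tilde{\mathbf E}\gamma_x\big)^{1/2}.\tag{2.11}$$

**Nash's argument.** Put $\tilde u=\tilde{\mathbf E}u(s)$ and $p_x=\max_{a\ni x}|\tilde u_a|$. Then $\|p\|_1\le2$ and $p\le\mu$. Neighbours share an arrow, so $p_x-p_y\le\tilde{\mathbf E}\Xi_x$ when $x\sim y$. Apply (1.1) to $p^{3/2}$ on the whole torus:
$$\|p\|^2\le\|p\|_1^{1/2}\|p^{3/2}\|\le C\sum_x\sqrt{p_x}\,\tilde{\mathbf E}\Xi_x+\frac CL\|p^{3/2}\|_1 .$$
The last term is at most $C\|p\|/L\le\frac12\|p\|^2+CL^{-2}$. Also $\mathbf E\|u(s)-\tilde u\|^2\le(\tau+1)D(s)$ by (2.4). With (2.11) and Cauchy–Schwarz, these bounds give
$$\mathcal E(s)\le C\Big[\tau D(s)+\sqrt{b\,v(\tau)D(s)}+L^{-2}+\sqrt\mu\sum_x\mathbf E\big(\Xi_x(s);\mathcal B_x(s)\big)\Big].$$

By (2.7), $\mathcal E$ is nondecreasing with derivative $D$. Cut $[T/2,T]$ into $N$ equal intervals and average the last inequality over one of them, $[s_1,s_2]$. Use $\tau/T\le1/b$ and $\sqrt{bv\mathcal E/T}\le\mathcal E/b+b^2v/T$. The result is $\mathcal E(s_1)\le(C/b)\mathcal E(s_2)+CK$, where $K$ is the bracket in (2.10). Iterating $N$ times from $\mathcal E(T)\le1$ gives $\mathcal E(0)\le C/T+CK$, which proves (2.10). ∎

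### 2.2 Proof of Theorem 1

Fix an integer $n\ge5$. Let $T\le L^2$ be large and put $r=\lceil T^{2/n}\rceil$. Let $f_y$ be the average load on the square of side $r$ at $y$. Then $\|\nabla f_y\|_1\le8$ and $\|\nabla f_y\|_\infty\le r^{-2}$. The responses $u^y$ are nonnegative and satisfy $\sum_yu_a^y=1$, so $\sum_y\Xi_x^y\le8$.

Apply Lemma 4 with $N=n^2$ and $J=N-n$ over a time $S\in[4^N,T]$, starting from the state of the flat process at a time $s\le T$. Average over $y$ and use (2.9) and translation invariance:
$$\mathbf E_0\|\nabla P_Sf_x(X(s))\|^2\le C\Big[\frac{T^{2/n^2}v(T^{1-1/n})}S+\frac1{L^2}+\frac{v(T)}{rS^{1-1/n}}\Big].$$
For $S\le4^N$ the left side is bounded. Integrating in $S$, the identity in (2.4) gives for all $s\le T$
$$\mathbf E_0f_x(\xi(s))^2\le C\big[T^{2/n^2}v(T^{1-1/n})\log T+T^{-1/n}v(T)\big].$$

Write $V(s)=\mathbf E_0\xi_x(s)^2$. By (2.1), $V(s)\le2V(s')+2V(s-s')$ for $s'\le s$, and so $V(s)\le\frac4s\int_0^sV$. By (2.2), the time average of $\mathbf E_0(\xi_x-f_x(\xi))^2$ over $[0,s]$ is at most $Cr^2\sqrt{v(T)}$. Hence
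$$v(T)\le C\big[T^{2/n^2}v(T^{1-1/n})\log T+T^{-1/n}v(T)+T^{4/n}\sqrt{v(T)}\big].$$
For large $T$ this implies
$$v(T)\le C\big[T^{2/n^2}v(T^{1-1/n})\log T+T^{8/n}\big].$$

Let $\beta$ be the upper limit, as $T\to\infty$, of $\sup_{L^2\ge T}\log v_L(T)/\log T$. It is finite by (2.2). We have shown that $\beta\le\max\{2/n^2+(1-1/n)\beta,\ 8/n\}$, so $\beta\le8/n$. As $n$ is arbitrary, $\beta=0$. ∎

### 2.3 Preliminaries for Theorem 2

The first lemma lets us change the size of the torus.

**Lemma 5.** *Let $B\subset\mathbb T_L$ be a square of side $\ell\ge3$, and let $B^\circ$ be its set of sites at distance at least $d\ge1$ from its outer layer. Identify $B$ with $\mathbb T_\ell$, and let $X'$ be the greedy process on $\mathbb T_\ell$ started from the restriction of $X(0)$. For $t\ge1$, the laws of $X$ and $X'$ on $B^\circ\times[0,t]$ differ in total variation by at most $C\ell^3t^2e^{-d/\sqrt t}$.*

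*Proof.* Work first on $\mathbb T_\ell$. By Lemma 1, the processes from $h$ and $h+e_z$ always differ by one extra ball. This ball moves to a neighbour at rate at most 4, and only when its site receives a ball in the process from $h$. With $f(h)=h_y$, the probability that it is at $y$ at time $s$ is $P_sf(h+e_z)-P_sf(h)$.

Let $u$ be the response for this $f$ with terminal time $s\le2t$, and put $\omega_a=\exp(2\operatorname{dist}(a,y)/\sqrt t)$. On the arrows with a given target $x$, the vector $u$ is constant and so $|(I-Q_x)(\omega u)|\le C\omega|u|/\sqrt t$. By (2.6), the time derivative of $\mathbf E\sum_a\omega_au_a^2$ is
$$\mathbf E\sum_a\omega_a\gamma_a+2\,\mathbf E\sum_x\lambda_x\big\langle(I-Q_x)(\omega u),\Delta_xu\big\rangle\ge-\frac Ct\,\mathbf E\sum_a\omega_au_a^2 .$$
Its terminal value is at most 8, so its initial value is at most $C$.

Thus, if $\lambda_z(h)>0$, the extra ball is at $y$ at time $s$ with probability at most $Ce^{-\operatorname{dist}(z,y)/\sqrt t}$. If $\lambda_z(h)=0$, the ball stays at $z$ until $\lambda_z$ becomes positive, and the strong Markov property gives the same bound. After entering a site the ball stays there for a unit of time with probability at least $e^{-4}$. So from the outer layer it reaches $B^\circ$ by time $t$ with probability at most $q=Ct\ell^2e^{-d/\sqrt t}$, whatever $h$ is.

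Now fix an event of the trajectory on $B^\circ\times[0,t]$. Let $\Phi_s$ be its conditional probability when $X|_B$ is continued after time $s$ by the dynamics of $\mathbb T_\ell$. The two dynamics have the same rates except on the outer layer, where one ball changes $\Phi_s$ by at most $q$. By Dynkin's formula $|\mathbf E\Phi_t-\Phi_0|\le16\ell tq$. ∎

The next lemma shows that an initial excess of small norm is forgotten, even on rare events.

**Lemma 6.** *Let $\|h_+\|^2\le W$, $q\ge2$, $y\ge1$ and $qy\sqrt W\le t$. Then for all $x$ and $k$,*
$$\mathbf P_h(X_x(t)\ge k)\le\mathbf P_0(X_x(t)\ge k)^{1-1/q}\exp(Cqy^2W/t)+5We^{-y/10}.$$
*If instead $\|h_-\|^2\le W$, the same holds for the event $X_x(t)\le k$.*

*Proof.* Say that a state has *no spike* if each site has a neighbour whose load is at least its own minus one. Rings preserve this property. We construct a pair $(X,Y)$, and write $w=(X-Y)_+$ and $\rho_a=(y/t)\,w_{z(a,Y)}$.

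For the first claim, start $Y$ from $0$, and let $X_z(0)$ be the maximum of $h_+$ over $z$ and its neighbours. Then $X(0)\ge h$. Each arrow rings for both processes at rate $1/2$, and for $Y$ alone at rate $\rho_a/2$.

For the second claim, start $X$ from $0$ and $Y$ from $h$. Each arrow rings for both at rate $(1-\rho_a)/2$, and for $Y$ alone at rate $\rho_a/2$.

In both cases $X$ has no spike. The process started from $0$ has its ring rates multiplied by $1\pm\rho_a$, and the other process is greedy. By Lemma 1(i), $\|w\|^2\le5W$ and $\max w\le\sqrt W$ throughout, so $q\rho_a\le1$.

Suppose $z$ is not a target in $Y$. Then it is a strict local maximum of $Y$. A neighbour $z'$ with $X_{z'}\ge X_z-1$ is therefore a target in $Y$ and has $w_{z'}\ge w_z$. Hence $\sum_z\lambda_z(Y)w_z\ge\|w\|_1/10$, and
$$\mathbf P\big(X(t)\not\le Y(t)\big)\le\mathbf E\|w(t)\|_1\le5We^{-y/10}.$$

By Girsanov's theorem for point processes, there is a measure $\mathbf P'$ under which the multipliers $1\pm\rho_a$ are removed. Under $\mathbf P'$ the process started from $0$ is greedy. Since $(1+\rho)^q-1-q\rho\le Cq^2\rho^2$ for $q|\rho|\le1$, and $\sum_a\rho_a^2\le40y^2W/t^2$, we have
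$$\mathbf E'\big[(d\mathbf P/d\mathbf P')^q\big]\le\exp(Cq^2y^2W/t).$$
Hölder's inequality completes the proof. ∎

### 2.4 Proof of Theorem 2

Call $\varepsilon$ *admissible* if the theorem holds for it. In this proof, *with high probability* means outside an event of probability at most $\exp(-t^c)$, where $c>0$ may depend on the fixed parameters.

**Every $\varepsilon>1/4$ is admissible.** Let $\theta=t^{-1/4}$ and $\varphi(y)=e^{\pm\theta y}$. Let $f$ be the average of $|\xi|$ on a square of side $r=\lfloor c/\theta\rfloor$. A median of $\xi$ on the square is at most $2f$ in absolute value. By (1.1), Cauchy–Schwarz and symmetry,
$$\mathbf E_0\varphi(\xi_x)\le\mathbf E_0e^{2\theta f}+Cr\,\mathbf E_0|\varphi(\xi_x)-\varphi(\xi_y)|,\qquad x\sim y.$$
For small $c$, Lemma 2 then gives $\frac d{ds}\mathbf E_0\varphi(\xi_x)\le C\theta^2\mathbf E_0e^{2\theta f}$. Since $\|\nabla f\|^2\le8r^{-2}$, (2.5) and Theorem 1 give
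$$\mathbf E_0e^{2\theta f}\le\exp\big(2\theta\sqrt{v(t)}+16\theta^2t/r^2\big)\le C .$$
Hence $\mathbf E_0e^{\theta|\xi_x(s)|}\le Ct$ for $s\le t$, which proves the claim.

**If $\varepsilon$ is admissible, so is every $\varepsilon'>0.99\,\varepsilon$.** Let $\delta$ correspond to $\varepsilon$, and fix $0<\eta<\min(\delta,0.01)/10$. By Lemma 5 we may assume $L\le t^{1/2+\eta}$. Put $t'=t^{0.99}$. Times $s\le t'$ are covered by the hypothesis, so let $s_0=s-t'>0$.

Let $B$ be the square of side $\ell=\lceil t^\eta\sqrt{t'}\,\rceil$ at $x$, and set
$$f(h)=\Big(1+\ell^{-2}\sum_{z\in B}\min\big(|h_z-2s_0|,\,t^{0.26}\big)^2\Big)^{1/2}.$$
Direct calculation gives $\|\nabla f\|_1\le C$, $\|\nabla f\|\le C/\ell$ and $\|\nabla f\|_\infty\le\mu=Ct^{-0.73}$.

The function $(1+L^{-2}\|h-c\|^2)^{1/2}$ has gradient of norm at most $C/L$. So by (2.5) and Theorem 1, at each time $s'\le t$ we have $\|\xi(s')\|^2\le L^2t^\eta$ with high probability. At such a state apply Lemma 4 with $N$ large and $J=N-1$, using $\Xi_x\le2\mu$. Since $\mu^{3/2}L^2t^\eta\le1$, we get
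$$\|\nabla P_Sf\|^2\le Ct^\eta/S\qquad\text{for }\ell^2\le S\le t.$$
At all states and for all $S$ we have $\|\nabla P_Sf\|^2\le C/\ell^2$.

By Markov's inequality, the time spent at the exceptional states is at most 1 with high probability. So the martingale for $f(X(s_0))$ has $\langle Z\rangle\le Ct^\eta\log t$ with high probability. As $\mathbf E_0f(X(s_0))\le\sqrt{v(t)}$, (2.5) gives $f(X(s_0))\le t^{2\eta}$ with high probability. The truncation in $f$ is inactive with high probability, because $0.26$ is admissible. Therefore, with high probability,
$$\sum_{z\in B}\big(X_z(s_0)-\lfloor2s_0\rfloor\big)^2\le W=Ct't^{6\eta}.$$

For the remaining time $t'$, pass to $\mathbb T_\ell$ by Lemma 5 and apply Lemma 6 with $q=2$ and $y=t^\eta$. This gives
$$\mathbf P_0\big(|\xi_x(s)|>t'^{\,\varepsilon}+1\big)\le2\exp\big(-t'^{\,\delta}/2+Ct^{8\eta}\big)+\exp(-t^c).$$
Since $8\eta<0.99\,\delta$, the claim follows. Iterating it proves the theorem. ∎

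### 2.5 Preliminaries for Theorem 3

Lemma 4 leaves some sites uncontrolled. The next lemma controls a prescribed site, at a cost polynomial in the nearby oscillation.

**Lemma 7.** *There is $H_0$ with the following property. Let $H\ge H_0$ be an integer with $H^{20}\le L$. Suppose $h$ has oscillation at most $H$ on the square of side $H^{20}$ at $x$. Then every response, or centred response, defined on $[0,H^{38}]$ satisfies*
$$\Xi_x(0)^2\le CH^{48}\int_0^{H^{38}}\sum_{|y-x|_\infty\le H^5+1}\mathbf E_h\big(\gamma_y+\|\nabla\psi\|_\infty^2\big)\,ds .$$

*Proof.* Put $\ell=H^{20}$, $t=H^{38}$ and $R=H^5$. Let $\mathcal A$ be the set of arrows with both ends within $\ell^\infty$-distance $R+1$ of $x$. Two arrows of $\mathcal A$ are *linked* if they have the same target at some time in $[0,t]$. We claim that, with probability at least $1/2$, the eight arrows meeting $x$ are connected by chains of links.

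Linked arrows carry equal values of $u$ at some time. So on the claimed event
$$\Xi_x(0)\le2\sum_{a\in\mathcal A}\sup_{s\le t}|u_a(s)-u_a(0)|.$$
The left side is deterministic, and the lemma follows from Cauchy–Schwarz and (2.8).

By Lemma 5 it suffices to show that, on $\mathbb T_\ell$, the claimed event has probability tending to 1 as $H\to\infty$. On this torus $\operatorname{Gap}h\le H$. By (2.1) and Theorem 1,
$$\mathbf E_h(\xi_y(s)-\min h)^2\le CH^2\qquad(s\le t).\tag{2.12}$$

*A surrounding contour.* Cut $[0,t]$ into $n=\lceil C\log H\rceil$ equal intervals. Let $S_i$ be the set of sites that have not been pits during the first $i$ intervals. At the start of the next interval, start a flat process with the same rings. Inspect it after a time uniform on $[0,t/n-1]$. Independently of the past, each site is then 32-tame in it with probability at least $1/2$. Lemma 1(ii), (2.12) and Remark 1 give
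$$\mathbf E|S_{i+1}|\le(1-c)\,\mathbf E|S_i|+C\ell^2H^2n/t .$$
For a suitable constant in the definition of $n$, it follows that $\mathbf E|S_n|\le CH^4\log H=o(R)$.

So, with probability tending to 1, one of the contours $\{y:|y-x|_\infty=j\}$, $1\le j\le R$, consists of sites that have all been pits. The arrows meeting such a contour are connected by links.

*Reaching the contour.* Fix an arrow $a$ meeting $x$, and let $f$ be the total load within $\ell^\infty$-distance $R$ of $x$. Place an extra ball on the target of $a$ at time $s$. The conditional probability that it is still within distance $R$ at time $t$ is $p(s)=\nabla_aP_{t-s}f(X(s))$. By (2.4) and (2.12),
$$\int_0^t\mathbf Ep(s)^2ds\le2\operatorname{Var}_hf(X(t))\le CR^4H^2 .$$
Hence $\mathbf Ep(s)\le CH^{-8}$ for some deterministic $s$. The ball placed at that time visits every one of the contours, with probability tending to 1.

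Whenever an arrow $b$ puts a ball on the site of the extra ball, the extra ball is afterwards at the new target of $b$. It stays there, and so does the target of $b$, until that site receives its next ball. Thus $a$ and the successive arrows $b$ form a chain of links that follows the extra ball. So $a$ is connected to the arrows meeting the contour found above. This holds for all eight choices of $a$ with probability tending to 1. ∎

**Lemma 8.** *Suppose $F$ is unchanged by adding a constant to all loads, and $\|\nabla F\|\le K$ at all states of gap at most $H$. Then $|F(h)-F(0)|\le CHKL\log L$ at all such states.*

*Proof.* Run the process from $h$, discarding balls that would raise a load above $\max h$. The gap stays at most $H$. Every site of minimal load grows at rate at least 2 until the state is constant, so this takes expected time at most $CH\log L$. The drift of $F$ is at most $\frac12\|\nabla F\|_1\le LK$ in absolute value. Apply Dynkin's formula. ∎

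We now show that large local oscillations are rare, uniformly in the size of the system.

**Lemma 9.** *Let $\varepsilon>0$, and let $\psi_x$ indicate that the oscillation on the square of side $r$ at $x$ exceeds $r^\varepsilon$. Let $t\le L$ be an integer, and suppose that $r$ and $\operatorname{Gap}h$ are at most $t^{1/400}$. Then for every square $B$ of side $t$,*
$$t^{-3}\int_0^t\sum_{x\in B}\mathbf E_h\psi_x(X(s))\,ds\le C_\varepsilon r^{-10}.$$

*Proof.* We may assume $r$ is large. Let $\beta(t)$ be the supremum of the left side over the permitted $L$, $h$ and $B$. Let $\beta_0(t)$ be its value for the flat process on $\mathbb T_t$. We first prove
$$\beta(t)\le\beta_0(t)+Ct^{-1/3}.\tag{2.13}$$
By Lemma 5 with $d=t^{2/3}$, we may take $L=t$ at a cost of $Ct^{-1/3}$.

Consider the response with $T=t$, $f=0$ and source $\psi=\sum_x\psi_x$, continued by zero after time $t$. Here $\|\nabla\psi\|_\infty\le r^2$, so $\|u\|_\infty\le tr^2$. Put $\mathcal D=\int_0^tD$. By (2.7),
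$$\|u(0)\|^2+\mathcal D=2\int_0^t\sum_x\mathbf E\langle u,\nabla\psi_x\rangle\,ds.\tag{2.14}$$
Let $a(x)$ be the arrow from $x$ to its right-hand neighbour. The vector $\nabla\psi_x$ is supported on arrows meeting the square of side $r$ at $x$. Hence
$$\sum_x\big|\langle u,\nabla\psi_x\rangle-2u_{a(x)}\mathcal L\psi_x\big|\le Cr^4\sum_y\Xi_y .$$

Put $H=\lceil2t^{1/400}\rceil$. By (2.1) and Theorem 2, $\operatorname{Gap}X(s)\le H$ with probability at least $1-t^{-20}$ for each $s\le t$. Applying Lemma 7 at each time gives
$$\int_0^t\mathbf E\sum_y\Xi_y^2\,ds\le CH^{96}(\mathcal D+r^4t^3).$$

By the product rule, the drift of $u_a\psi_x$ is the sum of $u_a\mathcal L\psi_x$, of $\psi_x$ times the drift (2.6) of $u_a$, and of a covariation term of size at most $2r\sqrt{\gamma_a}$. As $u(t)=0$, Cauchy–Schwarz gives
$$\Big|\int_0^t\sum_x\mathbf E\big(u_{a(x)}\mathcal L\psi_x\big)ds\Big|\le t\|u(0)\|+Cr\,t^{3/2}\mathcal D^{1/2}+r^2t^3 .$$

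Substituting these three estimates in (2.14), we find
$$\|u(0)\|^2+\mathcal D\le Ct\|u(0)\|+Cr^4H^{48}\big(t^{3/2}\mathcal D^{1/2}+r^2t^3\big).$$
Thus $\|\nabla U_0(h)\|\le Cr^4H^{48}t^{3/2}$ at all states of gap at most $t^{1/400}$. Lemma 8 gives
$$|U_0(h)-U_0(0)|\le Ct^{5/2+53/400}\log t\le Ct^{8/3},$$
which proves (2.13).

Let $t'=\lceil\sqrt t\,\rceil$, and suppose first that $r\le t'^{1/400}$. By Theorem 2, at each time up to $t$ the flat process on $\mathbb T_t$ has gap at most $t'^{1/400}$ with probability at least $1-C/t$. Cutting $[0,t]$ into intervals of length $t'$ and using translation invariance gives $\beta_0(t)\le\beta(t')+Ct^{-1/2}$.

If instead $r>t'^{1/400}$, then $r^\varepsilon\ge t^{\varepsilon/800}$, and Theorem 2 gives $\beta_0(t)\le C_\varepsilon/t$.

Iterate until the second case occurs. Every value of $t$ used is at least $r^{400}$, so the errors sum to at most $C_\varepsilon r^{-10}$. ∎

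### 2.6 Proof of Theorem 3

Let $u(s)$ be the centred response, so that $\|u(s)\|_1\le2$ and $\mathcal E'=D$. Let $p$ be the probability in the statement, and put $t=H^{8000}$. Let $R_x(h)$ be the least integer $k\in[H_0,H]$ such that the oscillation on the square of side $k^{20}$ at $x$ is at most $k$. Put $R_x=H$ if there is none, which cannot happen when $\operatorname{Gap}h\le H$.

Apply Lemma 7 at time $s'$ on each event $R_x=k$, and then sum over $x$ and $k$. For $s+2t\le T$ this gives
$$\int_s^{s+t}\mathbf E\Big(\sum_x\frac{\Xi_x^2}{R_x^{100}};\ \operatorname{Gap}\le H\Big)ds'\le C\sum_kk^{48+38+10-100}\int_s^{s+2t}D\le C\int_s^{s+2t}D.\tag{2.15}$$

**A Poincaré inequality on squares.** For a square $B$ of side $t$, let $O_B=\min_c\sum_a(u_a-c)^2$, where the sum is over arrows meeting $B$. By (1.1),
$$O_B\le C\Big(\sum_{x\in B}\Xi_x\Big)^2\le C\sum_{x\in B}R_x^{100}\sum_{x\in B}\frac{\Xi_x^2}{R_x^{100}}.\tag{2.16}$$

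Let $\sigma$ be independent and uniform on $[0,t]$. The event $R_x>k$ implies the event in Lemma 9 with $r=k^{20}$ and $\varepsilon=1/20$. So, when $\operatorname{Gap}X(s)\le H$,
$$\mathbf E\Big(\sum_{x\in B}R_x(X(s+\sigma))^{100}\ \Big|\ \mathcal F_s\Big)\le t^2\Big(H_0^{100}+C\sum_kk^{99-200}\Big)\le C_1t^2 .$$
Let $G_B$ be the event that the sum on the left is at most $2C_1t^2$. When $\operatorname{Gap}X(s)\le H$, it has conditional probability at least $1/2$. As $O_B(s)$ is $\mathcal F_s$-measurable and at most 4,
$$\mathbf EO_B(s)\le2\,\mathbf E\big(O_B(s);G_B\big)+4p .$$

Moreover $O_B(s)\le2O_B(s+\sigma)+2\sum_a(u_a(s+\sigma)-u_a(s))^2$, with the sum again over arrows meeting $B$. Sum over all $L^2$ squares, each site lying in $t^2$ of them. Bound the first term by (2.16) and (2.15), and the second by (2.8). We obtain
$$\sum_B\mathbf EO_B(s)\le Ct^3\big(\mathcal E(s+2t)-\mathcal E(s)\big)+CL^2p.\tag{2.17}$$

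**Larger scales.** Split $u$ into four functions $g_1,\dots,g_4$ on $\mathbb T_L$, according to the direction of the arrow. Use the unitary Fourier transform, with frequencies $\kappa\in(-\pi,\pi]^2$. For each $i$,
$$\sum_BO_B\ge c\sum_{|z|_\infty\le t/2}\|g_i-g_i(\cdot+z)\|^2\ge ct^2\sum_\kappa\min(1,t^2|\kappa|^2)\,|\hat g_i(\kappa)|^2 .$$
Also $\|g_i-g_j\|^2\le Ct^{-2}\sum_BO_B$. As the four means sum to zero, this controls the zero frequencies.

Let $t\le\ell\le L$. There are at most $CL^2/\ell^2$ frequencies with $0<|\kappa|<1/\ell$, and none if $\ell=L$. Each has $|\hat g_i(\kappa)|\le2/L$. Therefore
$$\|u\|^2\le C\ell^2t^{-4}\sum_BO_B+C\ell^{-2}\mathbf 1_{\ell<L}.$$
Combine this with (2.17), and average over the consecutive intervals of length $2t$ in $[s,s+\Lambda\ell^2]\subset[0,T]$. As $\mathcal E$ is nondecreasing, for a large absolute constant $\Lambda$ we get
$$\mathcal E(s)\le\tfrac18\,\mathcal E(s+\Lambda\ell^2)+C\ell^{-2}\mathbf 1_{\ell<L}+CL^4p.\tag{2.18}$$

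Apply (2.18) backwards from $T$ with $\ell=t,2t,4t,\dots$, for as long as $\ell\le L$ and the total time used is at most $T/2$. The last scale satisfies $\ell^2\ge c\min(T,L^2)\ge t^6$, if $H_0$ is large. Since $\mathcal E(T)\le4$,
$$\mathcal E(T/2)\le4(t/\ell)^3+C\ell^{-2}+CL^4p\le\frac C{\min(T,L^2)}+CL^4p .$$
Finally apply (2.18) another $\lfloor T/(2\Lambda L^2)\rfloor$ times with $\ell=L$. This gives the stated bound on $\mathcal E(0)$. ∎

### 2.7 Preliminaries for Theorem 4

The next lemma extends an exponential tail bound from a limited range to all values, with very little loss in its rate.

**Lemma 10.** *Let $A\ge1$ and $0<\theta\le1$, let $n$ be large in terms of $A$, and let $L\le2^{n+1}$. Suppose that*
$$\mathbf P_0(|\xi_x(s)|\ge k)\le e^{An-\theta k}+e^{-n^2}\qquad(s\le2^n,\ k\ge0).$$
*Then $\mathbf P_0(|\xi_x(s)|\ge k)\le4e^{An-\theta'k}$ for the same $s$ and $k$, where $\theta'=\theta(1-7A/n)$.*

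*Proof.* Let $a=\lfloor n^2/\theta\rfloor$ and $p(k)=\mathbf P_0(\xi_x(s)\ge k)$. For $k\le a$, the bound in the hypothesis is at most $2e^{An-\theta k}$.

Take independent flat processes $X'$ and $X''$, and let $\sigma$ be the first time that $\max_z(X''_z-X'_z)=a$. Cutting $[0,a]$ into $n^2$ equal intervals shows that $\mathbf P(|\xi'_z|+|\xi''_z|\ge a-1)\le Cn^2e^{2An-\theta a}$ at each time up to $2^n$. Sites grow at rate at most 4, so
$$\mathbf P(\sigma\le s)+p(a)\le CL^22^nn^2e^{2An-\theta a}\le e^{6An-\theta a}\le e^{-\theta'a}.$$

Let $X$ use the rings of $X''$ up to time $\sigma$ and those of $X'$ afterwards. Then $X$ is a flat greedy process, and $X\le X'+a$ at all times by Lemma 1. For $k\ge0$ it follows that
$$\{\xi_x(s)\ge k+a\}\subset\{\xi'_x(s)\ge k\}\cap\big(\{\sigma\le s\}\cup\{\xi''_x(s)\ge a\}\big).$$

By Lemma 1, adding a ring can only increase later loads. So, given $X''$, the first event on the right is increasing in the rings of $X'$ and the second is decreasing. By the Harris–FKG inequality [7, Theorem 20.4], an increasing and a decreasing event of a Poisson process are nonpositively correlated. Hence $p(k+a)\le p(k)e^{-\theta'a}$, and so $p(k)\le2e^{An-\theta'k}$ for all $k\ge0$.

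For the lower tail, define $\sigma$ using $X'-X''$ and reverse the two monotonicities. ∎

### 2.8 Proof of Theorem 4

We choose an absolute constant $A\ge1$ below, and then $n_0$ large in terms of $A$. Put $\varepsilon=10^{-10}$, $\theta=2^{-\varepsilon n_0}\le1/2$ and $\theta_n=\theta(1+n^{-1/2})$. We prove by induction, for $n\ge n_0/10$, that
$$\mathbf P_0(|\xi_x(s)|\ge k)\le e^{An-\theta_nk}+e^{-n^2}\qquad\text{if }k\ge0\text{ and }s\le2^n\le nL^2.\tag{$\mathrm H_n$}$$
In this proof the constants $C$ do not depend on $A$, $\theta$ or $n_0$.

**The first scales.** Let $n_0/10\le n\le n_0$. The bound is trivial for $k\le1/\theta$, so it is enough that $\mathbf P_0(|\xi_x(s)|>2^{\varepsilon n})\le e^{-n^2}$. If $L^2\ge2^n$ this follows from Theorem 2. Otherwise cut $[0,s]$ into $n$ intervals of length at most $L^2$, and use (2.1), Theorem 2 and a union bound.

**Setting up the induction step.** Let $n>n_0$. By Lemma 5 we may assume $L\le2^n$, at a cost of $e^{-2n^2}$. Put
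$$n'=\lceil n/10\rceil,\qquad H=\lceil n^3/\theta\rceil,\qquad M=H^{10^5},\qquad\ell=M^2 .$$
Then $\ell^{400}\le2^{n'}\le L$ if $n_0$ is large.

Apply Lemma 10 to $(\mathrm H_{n-1})$ and take a union bound over sites and integer times. Loads are nondecreasing, so this also controls intermediate times. Using (2.1) to join the two halves of $[0,2^n]$, we get
$$\mathbf P_0\Big(\sup_{s'\le2^n}\operatorname{Gap}X(s')>H\Big)\le e^{-3n^2}.\tag{2.19}$$

Next apply Lemma 10 to $(\mathrm H_{n'})$ on the torus of side $2^{n'}$, and then use Lemma 5. On every torus of side at least $\ell$,
$$\mathbf P_0(|\xi_x(s')|\ge k)\le4e^{An'-\theta'k}+e^{-n^3}\qquad(s'\le\ell),\tag{2.20}$$
where $\theta'=\theta_{n'}(1-7A/n')$. For large $n_0$ we have $(1-1/n)\theta'\ge\theta_n$.

This settles times $s\le\ell$, so let $T=s-\ell>0$. We treat the upper tail first.

**A local level.** Let $B$ be the square of side $\ell$ at $x$, let $\varphi(y)=\log(1+e^y)$, and define for real vectors $h$
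$$m(h)=\min_c\Big[c+\frac1M\sum_{z\in B}\varphi(h_z-c)\Big].$$
This is a smoothed mean of the $M$ largest loads in $B$, in the variational form of [15]. It is convex and increasing, it commutes with adding constants, and $m(h)\le\max_Bh+\log|B|+1$.

At the minimising $c$ we have $c\le m(h)$ and $\sum_B\varphi'(h_z-c)=M$. So at most $2M$ sites of $B$ have load above $m(h)$. Moreover
$$|m(h\pm e_z)-m(h)|\le M^{-1}\min\{1,\ e\,\varphi'(h_z-c)\}\qquad(z\in B).$$
Hence $\|\nabla m\|_\infty\le1/M$ and $\|\nabla m\|_1\le C$.

**The fluctuation of the level.** Consider the martingale $Z$ for $m(X(T))$. The last $M$ units of time contribute at most $C$ to $\langle Z\rangle_T$, since $\|\nabla m\|^2\le C/M$. When a time $S\ge M$ remains, Theorem 3 bounds the integrand by $C/S+C/L^2+CL^4p_S$, where $\mathbf E_0p_S\le e^{-3n^2}$ by (2.19). Recall that $T\le2^n\le nL^2$. By Markov's inequality, the event
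$$G=\{\langle Z\rangle_T\le Cn,\ \operatorname{Gap}X(T)\le H\}$$
has probability at least $1-e^{-2n^2}$. By (2.5),
$$\mathbf E_0\big(e^{\theta_nm(\xi(T))};G\big)\le\exp\big(\theta_n\mathbf E_0m(\xi(T))+Cn\big).\tag{2.21}$$

**The mean of the level.** Use Lemma 9 with $r=\ell$, $t=\ell^{400}$ and exponent $10^{-6}$, starting at time $T-t$. By (2.19) and translation invariance, there is $T'\in[T-t,T]$ at which the oscillation on $B$ exceeds $H^{1/5}$ with probability at most $C\ell^{-10}+e^{-3n^2}$. If $T<t$ we take $T'=0$.

The expected oscillation on $B$ at time $T'$ is then at most $H^{1/5}+C$. Here the event in (2.19) is handled by Cauchy–Schwarz and (2.2). Since $\mathbf E_0\xi_x(T')=0$,
$$\theta_n\mathbf E_0m(\xi(T'))\le\theta_n\big(H^{1/5}+\log|B|+C\big)\le Cn .$$

To pass from $T'$ to $T$, compare $X$ with a flat process started at time $T-T'$. By Lemma 1,
$$\mathbf E_0m(\xi(T))\le\mathbf E_0m(\xi(T'))+\mathbf E_0\|\xi(T-T')\|_\infty .$$
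Since $T-T'\le2^{n'}$, we may use $(\mathrm H_{n'})$ with $k=(An'+10n)/\theta_{n'}$. With Cauchy–Schwarz and (2.2), it bounds the last term by $k+CL^22^{n/2}e^{-5n}\le k+C$. Thus
$$\theta_n\mathbf E_0m(\xi(T))\le An'+Cn.\tag{2.22}$$

**The last $\ell$ units of time.** On $G$, the positive part of $X(T)-\lceil m(X(T))\rceil$ on $B$ has squared norm at most $W=2MH^2$. Pass to $\mathbb T_\ell$ by Lemma 5, and apply Lemma 6 with $t=\ell$, $q=n$ and $y=n^3$. Its hypothesis holds, and $qy^2W/t\le1$. Together with (2.20), this gives on $G$, for every real $j$,
$$\mathbf P_0\big(\xi_x(s)\ge m(\xi(T))+1+j\ \big|\ \mathcal F_T\big)\le Ce^{An'-\theta_nj}+e^{-2n^2}.$$
Put $j=k-1-m(\xi(T))$, take expectations, and use (2.21) and (2.22):
$$\mathbf P_0(\xi_x(s)\ge k)\le\exp(2An'+Cn-\theta_nk)+2e^{-2n^2}.$$

The lower tail has the same bound, using $m(-h)$ and the second part of Lemma 6. Since $n'\le n/4$ and $C$ does not depend on $A$, a large absolute $A$ gives $(\mathrm H_n)$. This completes the induction.

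For large $L$, take the largest $n$ with $2^n\le nL^2$. Then $2^n\ge L^2\log L$ and $n\le C\log L$. The theorem follows from $(\mathrm H_n)$ and Lemma 10, after renaming constants. Bounded $L$ are covered by increasing $A$, since $X_x(t)$ is dominated by a Poisson variable of mean $4t$. ∎

### 2.9 Proof of Theorem 5

Modulo constants, the state $0$ can be reached from every state, so there is a single closed class. By (2.2), the time averages of $\mathbf E_0\operatorname{Gap}X(t)$ are at most $4L^2$. Hence this class is positive recurrent, the law of the flat process converges to a unique invariant law $\pi$, and $\mathbf E_\pi\operatorname{Gap}<\infty$. We may therefore assume that $L$ is large.

Put $T=L^2\log L$, and let $\tau$ be an independent time, uniform on $[T/2,T]$. By Theorem 4,
$$\sup_{s\le T}\mathbf E_0\big(\operatorname{Gap}X(s)\big)^2\le C\log^2L,\qquad\mathbf P_0\Big(\sup_{s\le T}\operatorname{Gap}X(s)>\log^2L\Big)\le L^{-20}.\tag{2.23}$$

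**States of small gap.** Let
$$f(h)=\log\sum_xe^{h_x}+\log\sum_xe^{-h_x},\qquad F(h)=\mathbf E_hf(X(\tau)).$$
Then $\operatorname{Gap}\le f\le\operatorname{Gap}+4\log L$ and $\|\nabla f\|_1\le C$.

Suppose $\operatorname{Gap}h\le\log^2L$. Apply Theorem 3 with $H=\lceil2\log^2L\rceil$ at each time in $[T/2,T]$, using (2.1) and (2.23). It shows that $\nabla F(h)$ minus its mean has norm at most $CL^{-1-c}$. The mean is negligible, because
$$\sum_a\nabla_aF(h)=2\mathcal LF(h)=\frac4T\big(P_Tf(h)-P_{T/2}f(h)\big)=O\Big(\frac{\log^2L}T\Big).$$
Lemma 8 gives $F(h)\le F(0)+1$. So for an absolute constant $C_2\ge1$,
$$\mathbf E_h\operatorname{Gap}X(\tau)\le C_2\log L\qquad\text{whenever }\operatorname{Gap}h\le\log^2L.\tag{2.24}$$

**States of large gap.** Let $K=\lceil8C_2\log L\rceil\le\log^2L$, and suppose $g=\operatorname{Gap}h\ge2K$. Either at least half the loads are at most $\max h-K$, or at least half are at least $\min h+K$.

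In the first case put $h^*=\max(h,\max h-K)$. This state dominates $h$, has gap $K$, and has average load at most $\max h-K/2$. Run $X$, $X^*$ and $X^0$ from $h$, $h^*$ and $0$ with the same rings. If $\nu$ is the number of balls per site added by time $\tau$, Lemma 1 gives
$$\max X(\tau)\le\max h-K/2+\nu+\operatorname{Gap}X^*(\tau),\qquad\min X(\tau)\ge\min h+\nu-\operatorname{Gap}X^0(\tau).$$
Hence $\operatorname{Gap}X(\tau)\le g+Y$, where
$$Y=-K/2+\operatorname{Gap}X^*(\tau)+\operatorname{Gap}X^0(\tau).$$
In the second case the same bound follows with $h^*=\min(h,\min h+K)$.

By (2.24), $\mathbf EY\le-K/4$. By (2.1) and (2.23), $\mathbf EY^2\le CK^2$. Therefore
$$\mathbf E_h\big(\operatorname{Gap}X(\tau)\big)^2\le g^2-Kg/2+CK^2 .$$
By (2.1) and (2.23), this also holds when $g<2K$, with a larger $C$.

Observe the flat process at the partial sums $t_0=0,t_1,\dots$ of independent copies of $\tau$. Summing the last inequality gives $\frac1n\sum_{i<n}\mathbf E_0\operatorname{Gap}X(t_i)\le CK$. Convergence to $\pi$ and Fatou's lemma give $\mathbf E_\pi\operatorname{Gap}\le C\log L$.

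**All times.** Run a process $X$ from $\pi$ and a flat process $X^0$ with the same rings. By (2.1),
$$\operatorname{Gap}X^0(t)\le\operatorname{Gap}X(t)+\operatorname{Gap}X(0),$$
so $\mathbf E\operatorname{Gap}X^0(t)\le2\,\mathbf E_\pi\operatorname{Gap}$. The total jump rate is constant, so $\pi$ is also invariant for the jump chain. The same bound therefore holds after any fixed number of balls.

**The lower bound.** Start from $\pi$ and let $s=\frac14\log L$. A given site has no ring on its four edges during $[0,s]$ with probability $1/L$. These events are independent over a set of at least $L^2/5$ pairwise non-adjacent sites. So, with probability tending to 1, some load stays fixed while the average load rises by at least $s$. On that event $\operatorname{Gap}X(0)+\operatorname{Gap}X(s)\ge s$. Hence $\mathbf E_\pi\operatorname{Gap}\ge c\log L$. ∎
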